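# Asymptotic stability of chiral domain walls of either handedness in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the undamped one-dimensional Landau–Lifshitz equation with Dzyaloshinskii–Moriya interaction of strength $\varepsilon$. For every $\varepsilon>0$ we prove that each small finite-energy perturbation of the Bloch wall converges locally to a traveling wall with a definite limiting velocity. No symmetry, decay or extra regularity is assumed. The same holds for all but finitely many $\varepsilon\in[-2/3,0)$. There the wall has the energetically unfavorable handedness and carries an internal mode, for which we verify the Fermi golden rule. We also prove global well-posedness in the energy space, and orbital stability down to the threshold of linear instability.

## 1. Introduction

Let $m:\mathbb R\times\mathbb R\to\mathbb S^2$ solve
$$m_t=m\times(m_{xx}-2\varepsilon e_1\times m_x+m_3e_3)=m\times(m_{xx}+m_3e_3)+2\varepsilon m_1m_x. \tag{1}$$
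The Hamiltonian is
$$E(m)=\int \tfrac12|m_x|^2+\tfrac12(1-m_3^2)-2\varepsilon m_2\partial_xm_3 .$$
Put $b=\operatorname{sech}x$ and $p=\tanh x$. The Bloch wall $m_0=(0,b,p)$ is stationary for every $\varepsilon$. The energy space of walls is
$$\mathcal X=\{m:\mathbb R\to\mathbb S^2:\ m-m_0\in H^1\}.$$

Rotation by $\pi$ about $e_3$ changes the sign of $\varepsilon$. So $\varepsilon<0$ describes the wall of opposite handedness in the same material, and that wall is a saddle point of $E$. The ferromagnetic regime is $|\varepsilon|<2/\pi$. Set
$$L_\varepsilon=-\partial_x^2+1-2b^2+2\varepsilon b,\qquad \varepsilon_*=\inf\{\varepsilon:\ L_\varepsilon\ge0\text{ on }b^\perp\}.$$

### Known results

The best previous results for (1) are due to Ibrahim, Melcher and Shimizu [IMS]. They work with solutions in $m_0+H^2$ and prove:

- orbital stability of $m_0$ for $\varepsilon>0$, and instability for $\varepsilon<\varepsilon_*$ (numerically $\varepsilon_*\approx-1.3$);
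- stability for $\varepsilon>\varepsilon_*$ in the symmetric class where $m_1,m_3$ are odd and $m_2$ is even;
- integrated local decay, in the symmetric class and for $\varepsilon>0$.

The symmetry pins the wall and excludes the traveling walls of Komineas, Melcher and Venakides [KMV]. Without it, asymptotic stability was open for every $\varepsilon\neq0$, and [IMS] leave orbital stability open for $\varepsilon_*\le\varepsilon\le0$.

Related models have different structure. Côte and Ignat [CI] treat walls with damping. Li, Wang and Zhao [LWZ] treat an integrable nanowire model, equivalent to $\varepsilon=0$, for weighted $H^6$ perturbations. Bahri [Ba] treats easy-plane dark solitons. Chen, Li and Yang [CLY] treat moving kinks with an internal mode in Lorentz-invariant scalar field equations.

### New results

**Theorem 1.** Let $\varepsilon\in\mathbb R$. For every datum in $\mathcal X$, equation (1) has a unique solution $m\in C(\mathbb R;\mathcal X)$ with $m_x\in L^4_{\rm loc}(\mathbb R;L^\infty)$. The energy is conserved, and the solution depends continuously on the datum in $C([-T,T];\mathcal X)$ for every $T$.

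**Theorem 2.** Let $\varepsilon>\varepsilon_*$. If $\delta=\|m(0)-m_0\|_{H^1}$ is small enough, then
$$\sup_t\inf_y\|m(t,\cdot+y)-m_0\|_{H^1}\le C\delta .$$

Together with [IMS], this decides orbital stability for every $\varepsilon\ne\varepsilon_*$.

For $\varepsilon\ge-2/3$, $\varepsilon\ne0$, we show below that $\beta=\langle L_\varepsilon^{-1}b,b\rangle$ is defined and nonzero. We also construct a smooth family of traveling walls $Q_c(x-ct)$, for small $|c|$, with $Q_0=m_0$.

**Theorem 3 (main theorem).** There is a finite, possibly empty, set $\mathcal Z\subset[-2/3,0)$ with the following property. Let
$$\varepsilon\in(0,\infty)\cup\big([-2/3,0)\setminus\mathcal Z\big).$$
If $m(0)\in\mathcal X$ and $\delta=\|m(0)-m_0\|_{H^1}$ is small enough, there are $C^1$ functions $y(t),c(t)$ and a number
$$c_+=-\beta^{-1}\int b(x)\,m_1(0,x)\,dx+O(\delta^2) \tag{2}$$
such that $\dot y(t)\to c_+$ and $c(t)\to c_+$ as $t\to+\infty$, and
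$$m(t,\cdot+y(t))-Q_{c_+}\to0\quad\text{locally uniformly and weakly in }H^1 .$$
Moreover, for some $\gamma=\gamma(\varepsilon)>0$,
$$\int_0^\infty\big\|e^{-2\gamma|x|}\big(m(t,\cdot+y(t))-Q_{c(t)}\big)\big\|_{H^1}^r\,dt\le C\delta^2, \tag{3}$$
with $r=2$ if $\varepsilon>0$ and $r=4$ if $\varepsilon<0$.

By (2), a typical perturbation sets the wall in motion. Since $2/3>2/\pi$, both handednesses are asymptotically stable throughout the ferromagnetic regime, apart from finitely many couplings.

We do not prove that $\mathcal Z$ is empty. We make no claim about asymptotic stability for $\varepsilon_*<\varepsilon<-2/3$, for $\varepsilon=0$, or for fast walls.

### Method

We combine a virial estimate in the style of Kowalczyk, Martel and Muñoz [KMM] with a smoothing estimate, following Cuccagna and Maeda [CM]. Basing the virial on Haldane's momentum [Ha] is an idea of [IMS]. Our golden rule functional is modeled on [KM, M2]. Three further ingredients are needed.

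1. Equation (1) has no Galilean invariance and no conserved mass, and the virial of [IMS] is not coercive in a moving frame. We correct it by a mass term whose weight decays at both ends of the line (§7.1).
2. We subtract the modulated wall by a rotation of the sphere. This preserves the quasilinear structure exactly (§6).
3. One Darboux transformation, in the spirit of [CGNT, M1], reduces the spectral problem to an explicit fourth-order operator (§4). The golden rule constant can then be computed to first order in $\varepsilon$ (§5).

Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb R)$, and a prime denotes $\partial_x$. Constants may depend on $\varepsilon$, except in §5.

## 2. Proof of Theorem 1

We use two known facts.

- Data in $\mathcal X\cap(m_0+H^4)$ have a unique maximal solution continuous in that space. It continues as long as its $H^4$ distance to $m_0$ stays bounded [IMS, Proposition D.1]. We call these solutions *regular*. They conserve $E$.
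- Let $U(t,x)$ be real, locally bounded and smooth in $x$, with $|\partial_x^jU|\le C_j$ for $j\ge2$. On short intervals $I$, solutions of $iq_t+q_{xx}-Uq=f$ satisfy
$$\|q\|_{L^4_IL^\infty}\lesssim\|q\|_{L^\infty_IL^2}+\|f\|_{L^1_IL^2}.$$
The constant and the admissible length of $I$ depend only on the $C_j$. This follows from Fujiwara's dispersive estimate [Fu]; see [Ca, §2.1].

**Energy bound.** Let $m$ be regular and put $n(t)=\int(1-m_3^2)$. Then $\|m_x\|^2\le4E+16\varepsilon^2n$. One integration by parts gives $|\dot n|\lesssim\|m_x\|^2+n$. So $\|m_x\|$ is bounded on bounded time intervals, in terms of $\|m(0)-m_0\|_{H^1}$.

**Strichartz bound.** We use a twisted version of the Hasimoto transform of [CSU]. An oriented orthonormal frame along $m$ identifies tangent vectors with complex numbers, and $m\times$ with $i$. The covariant derivatives become $D_x=\partial_x+iA_1$ and $D_t=\partial_t+iA_0$.

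Let $q$ represent $m_x$, and let $k$ represent $e_3-m_3m$. Then $|k|\le1$ and $D_xk=-m_3q$. Differentiating (1) gives
$$D_tq=iD_x^2q+2\varepsilon m_1D_xq+2\varepsilon m_1'q+im_3'k-im_3^2q. \tag{4}$$
The curvature identity reads
$$\partial_tA_1-\partial_xA_0=m\cdot(m_x\times m_t)=\tfrac12(|m_x|^2+m_3^2)'. \tag{5}$$

Choose the frame so that $A_1=\varepsilon m_1$. Then
$$iD_x^2+2\varepsilon m_1D_x=i\partial_x^2-\varepsilon m_1'+i\varepsilon^2m_1^2 .$$
By (1), $\partial_tm_1=((m\times m_x)_1+\varepsilon m_1^2)'+m_2m_3$. So after a rotation of the frame depending only on $t$,
$$A_0=-\tfrac12(|q|^2+m_3^2)+\varepsilon(m\times m_x)_1+\varepsilon^2m_1^2+\varepsilon\int_0^xm_2m_3 .$$
The last term is $|\varepsilon|$-Lipschitz in $x$. It therefore differs by a bounded function from its mollification $U$, and $|\partial_x^jU|\le C_j$ for $j\ge1$, independently of $m$. Hence
$$|iq_t+q_{xx}-Uq|\lesssim|q|+|q|^3 .$$
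If $\|q\|\le R$ on a short interval $I$, we get
$$\|q\|_{L^4_IL^\infty}\lesssim R\big(1+|I|^{1/2}\|q\|_{L^4_IL^\infty}^2\big).$$
By continuity, $\|m_x\|_{L^4_IL^\infty}\lesssim R$ when $|I|\le\tau(R)$.

**Differences.** Let $m,\tilde m$ be two solutions bounded in $\mathcal X$, with derivatives in $L^2_tL^\infty_x$. Put $d=m-\tilde m$. The principal term of (1) contributes $-\int d\cdot(m'\times\tilde m')$ to $\frac12\frac d{dt}\|d\|^2$.

The components along $m$ of these three vectors satisfy
$$m'\cdot m=0,\qquad d\cdot m=\tfrac12|d|^2,\qquad|\tilde m'\cdot m|\le|\tilde m'||d| .$$
Three vectors orthogonal to $m$ have zero determinant, so $|d\cdot(m'\times\tilde m')|\lesssim|d|^2|m'||\tilde m'|$. For the transport term, write $m_1m'-\tilde m_1\tilde m'=m_1d'+d_1\tilde m'$ and integrate by parts. We obtain
$$\Big|\frac d{dt}\|d\|^2\Big|\lesssim\big(1+\|m'\|_\infty^2+\|\tilde m'\|_\infty^2\big)\|d\|^2. \tag{6}$$
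This gives uniqueness. With $\tilde m=m_0$ it also bounds $\|m-m_0\|$.

**Regular solutions are global.** Apply $D_x^j$ to (4), commute using (5), and pair with $D_x^jq$. The term $iD_x^2$ drops out, and the transport term is integrated by parts. The remaining terms are bounded functions times products of factors $D_x^aq$ carrying at most $j$ derivatives in total.

For $j=1$ this gives
$$\Big|\frac d{dt}\|D_xq\|^2\Big|\lesssim(1+\|q\|_\infty^2)(\|D_xq\|^2+\|q\|^2).$$
So $\|q\|_\infty$ is locally bounded in time. For $j=2,3$, the Gagliardo–Nirenberg inequalities bound the products in $L^2$ by $C(\|q\|_\infty)\sum_{a\le j}\|D_x^aq\|$. Gronwall's lemma then excludes blow-up.

**General data.** Approximate the datum in $\mathcal X$ by regular data. By (6), the solutions $m^k$ converge in $C_tL^2$ on bounded intervals. The limit $m$ is a solution obeying the bounds above.

The last two terms of $E$ are continuous under $L^2$ convergence of sequences bounded in $\mathcal X$. Hence $E(m(t))\le E(m(0))$. Solving backwards from time $t$ and using uniqueness gives equality.

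If $t_k\to t$, then $m^k(t_k)\to m(t)$ in $L^2$, and the energies converge. So the convergence is strong in $H^1$. Thus $m^k\to m$ in $C([-T,T];\mathcal X)$. The same argument applies to any convergent sequence of data. ∎

By this continuity, the integrated identities and estimates below need only be derived for regular solutions.

## 3. Coordinates, momentum, and proof of Theorem 2

Let $m_0^\perp=(0,-p,b)$, so that $m_0'=bm_0^\perp$ and $(m_0^\perp)'=-bm_0$. Given a $C^1$ function $y(t)$, put $\sigma=\dot y$ and write
$$m(t,x+y(t))=w_1m_0^\perp+w_2e_1+w_3m_0,\qquad w_1+iw_2=\frac{2v}{1+|v|^2},\quad w_3=\frac{1-|v|^2}{1+|v|^2}.$$

In the coordinate $v$, the metric is $4|dv|^2/(1+|v|^2)^2$ and $m\times$ is multiplication by $i$. The gradients of $w_1,w_2,w_3$ are $(1-v^2)/2$, $i(1+v^2)/2$ and $-v$. The vector $m_x$ is represented by
$$X=v'+\tfrac b2(1+v^2).$$
Equation (1) becomes $v_t=\mathcal G_\sigma[v]$, where
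$$\mathcal G_\sigma[v]=i\Big[X'+bvX-\frac{2\bar vX^2}{1+|v|^2}+(bw_1+pw_3)\Big(\frac b2(1-v^2)-pv\Big)\Big]+(\sigma+2\varepsilon w_2)X. \tag{7}$$

Since $p^2=1-b^2$, we have $\mathcal G_\sigma[v]=\mathcal F_\sigma[v]+b\,\mathcal B(b,p,\sigma,v,v')$. Here $\mathcal B$ is smooth and affine in $v'$, and
$$\mathcal F_\sigma[v]=i\Big[v''-\frac{2\bar vv'^2}{1+|v|^2}-w_3v\Big]+(\sigma+2\varepsilon w_2)v'. \tag{8}$$
Expanding (7) gives
$$i\mathcal G_0[v]=L_0v+\varepsilon b(v-\bar v)+2bp\,v(v+\bar v)+2(\varepsilon-b)(v-\bar v)v'+\text{terms of order}\ge3. \tag{9}$$

**Momentum.** For $Y,Z\in\mathbb C$ define
$$\alpha_v(Y)=\frac{\operatorname{Im}(\bar vY)}{1+|v|^2},\qquad\omega_v(Y,Z)=\frac{\operatorname{Im}(\bar YZ)}{(1+|v|^2)^2}.$$
Since $d\alpha=2\omega$, every function $v(t,x)$ satisfies
$$\partial_t\,\alpha_v(v')=\partial_x\,\alpha_v(v_t)+2\omega_v(v_t,v'). \tag{10}$$
Define
$$P[v]=\int bw_2-2\alpha_v(v') .$$
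By (10), the formula for the gradient of $w_2$, and (5),
$$\frac d{dt}P[v]=4\int\omega_v(X,v_t)=\int m\cdot(m_x\times m_t)=0 .$$
This holds for any choice of $y(t)$.

**Proof of Theorem 2.** The operator $L_0$ has spectrum $\{0\}\cup[1,\infty)$ and kernel spanned by $b$. So it is $H^1$-coercive on $b^\perp$. The same holds for $L_\varepsilon$ when $\varepsilon>\varepsilon_*$: either $L_\varepsilon\ge L_0$, or $L_\varepsilon$ is a proper convex combination of $L_0$ and $L_{\varepsilon_*}$.

While $m$ is close to the translates of $m_0$, choose $y$ by the implicit function theorem so that $v=v_1+iv_2$ has $v_1\perp b$. Then $\|v\|_{H^1}$ is comparable to the distance from $m$ to those translates. We have
$$E(m)-E(m_0)=2\langle L_0v_1,v_1\rangle+2\langle L_\varepsilon v_2,v_2\rangle+O(\|v\|_{H^1}^3)$$
(see [IMS, §4.2]), and $P[v]=2\langle b,v_2\rangle+O(\|v\|_{H^1}^2)$.

For large $K$, the conserved quantity $E(m)-E(m_0)+KP^2$ is therefore comparable to $\|v\|_{H^1}^2$. A continuity argument, as in [GSS], finishes the proof. ∎

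If $\varepsilon>\varepsilon_*$ and $\varepsilon\ne0$, then $L_\varepsilon$ is invertible. For $\varepsilon>0$ it is positive. For $\varepsilon<0$ it is negative on $b$ and coercive on a hyperplane, so its only nonpositive eigenvalue is negative. Also $\beta\ne0$: otherwise $f=L_\varepsilon^{-1}b$ would lie in $b^\perp$ and satisfy $\langle L_\varepsilon f,f\rangle=0$.

## 4. The linearized operator

From now on $\varepsilon\ge-2/3$ and $\varepsilon\ne0$. Write $\vec v=(v,\bar v)$, and for $U=(U^+,U^-)$ put $U^*=(\overline{U^-},\overline{U^+})$.

By (9), the linearized equation is $i\vec v_t=\mathcal H\vec v$, where
$$(\mathcal HU)^\pm=\pm L_0U^\pm+\varepsilon b(U^+-U^-).$$
This operator anticommutes with $*$. It is symmetric for the form
$$[U,\tilde U]=\int U^+\overline{\tilde U^+}-U^-\overline{\tilde U^-}.$$

**Lemma 4.** We have $\varepsilon_*<-2/3$. Moreover:

1. The equations $\mathcal HU=\pm U$ have no nonzero bounded solution.
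2. If $\varepsilon>0$, then $\mathcal H$ has no nonzero real eigenvalue.
3. If $-2/3\le\varepsilon<0$, the nonzero real eigenvalues are $\pm\lambda$, with $\frac12<\lambda<1$ and $1-\lambda\le C\varepsilon^2$ for an absolute constant $C$. The eigenspaces are spanned by $\xi$ and $\xi^*$, where $\xi$ is real and odd and $[\xi,\xi]>0$.

*Proof.* With $f=U^++U^-$ and $g=U^+-U^-$, the equation $\mathcal HU=\nu U$ reads
$$L_\varepsilon g=\nu f,\qquad L_0f=\nu g .$$
Let $F=\partial_x+p$. Then $F^*F=L_0$, $FF^*=1-\partial_x^2$ and $FbF^*=-\partial_xb\,\partial_x+b^3$. Hence $a=Ff$ solves $\mathcal Ma=\nu^2a$, where
$$\mathcal M=FL_\varepsilon F^*=\partial_x^4-2\partial_x(1+\varepsilon b)\partial_x+1+2\varepsilon b^3 .$$
For $\nu\ne0$ this correspondence is invertible, with $g=F^*a/\nu$ and $f=L_\varepsilon g/\nu$. We may take $a$ real.

The essential spectrum of $\mathcal M$ is $[1,\infty)$. The quadratic form of $\mathcal M-1$ is
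$$B(a)=\int a''^2+2(1+\varepsilon b)a'^2+2\varepsilon b^3a^2 .$$

We use two consequences of the standard asymptotics for ODEs with exponentially convergent coefficients.

- A bounded solution with $\nu^2=1$ has exponentially decaying derivatives. Hence $B(a)=0$.
- A nonzero $L^2$ solution with $\nu^2>1$ behaves at each end like a nonzero multiple of $e^{-\sqrt{1+|\nu|}\,|x|}$, together with its derivatives.

*The case $\varepsilon>0$.* Here $B$ is positive definite. This proves (1) and excludes eigenvalues $\nu^2\le1$. For an eigenfunction with $\nu^2>1$, multiply the equation by $2xa'+a$:
$$0=\int4a''^2+4(1+\varepsilon b)a'^2-2\varepsilon xb'a'^2-2\varepsilon x(b^3)'a^2 .$$
All terms are nonnegative, so $a=0$.

*The case $-2/3\le\varepsilon<0$, below the threshold.* We have $\int_0^\infty xb^3\le\int_0^\infty b^2p=\frac12$. If $a(0)=0$, it follows that $\int b^3a^2\le\frac12\|a'\|^2$, and so
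$$B(a)\ge\|a''\|^2+(2-3|\varepsilon|)\|a'\|^2\ge\|a''\|^2. \tag{11}$$
On the other hand, $B<0$ on a wide bump function. So $\mathcal M$ has exactly one eigenvalue $\lambda^2$ below $1$, and it is simple. Its eigenfunction $a_1$ has $a_1(0)\ne0$, so $a_1$ is even and $\xi$ is odd.

Let $B_0(a)=\|a''\|^2+\frac23\|a'\|^2+\frac34\|a\|^2$. By Fourier inversion and Cauchy–Schwarz,
$$\|a\|_\infty^2\le\frac{B_0(a)}{2\pi}\int\frac{dk}{k^4+\frac23k^2+\frac34}=\frac{B_0(a)}{\sqrt3\,(\frac23+\sqrt3)^{1/2}}\le\frac25B_0(a).$$
Since $2|\varepsilon|\int b^3\le2\pi/3$, we get
$$\langle\mathcal Ma,a\rangle\ge\tfrac14\|a\|^2+\big(1-\tfrac{4\pi}{15}\big)B_0(a).$$
Thus $\lambda>\frac12$. Because $F^*H^2=H^1\cap b^\perp$, the operator $L_\varepsilon$ is coercive on $b^\perp$. Coercivity is an open condition in $\varepsilon$, so $\varepsilon_*<-2/3$. Also $[\xi,\xi]=\langle f,g\rangle=\langle L_\varepsilon g,g\rangle/\lambda>0$.

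The bound $B(a)\ge\frac23\|a'\|^2-\pi|\varepsilon|\,\|a\|\|a'\|$ gives $1-\lambda\le C\varepsilon^2$.

*At the threshold.* Let $a$ be bounded with $\mathcal Ma=a$. The function $\tilde a=a_1(0)a-a(0)a_1$ vanishes at $0$, and $B(\tilde a)=a(0)^2B(a_1)\le0$. By (11), $\tilde a=0$. Since $\lambda\neq1$, this forces $a=0$.

*Above the threshold.* We propagate signs from infinity, in the spirit of the argument of Collot, Germain and Pacherie used in [IMS]. An eigenfunction with $\nu^2>1$ can be normalized so that $a,-a',a''>0$ near $+\infty$.

On the maximal half-line where these inequalities hold, $h=a'''-2(1+\varepsilon b)a'$ satisfies
$$h'=(\nu^2-1-2\varepsilon b^3)a>0,\qquad h(+\infty)=0 .$$
So $h<0$ and $a'''<0$. The three positive functions $a,-a',a''$ are therefore decreasing there, and the half-line must be all of $\mathbb R$. This contradicts $a\in L^2$. ∎

The kernel of $\mathcal H$ is spanned by $d_0=(b,b)$. The vector $d_1=(L_\varepsilon^{-1}b,-L_\varepsilon^{-1}b)$ satisfies $\mathcal Hd_1=d_0$ and $[d_0,d_1]=2\beta\neq0$.

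Let $\mathcal D$ be the span of $d_0,d_1$, together with $\xi,\xi^*$ when $\varepsilon<0$. The form is nondegenerate on $\mathcal D$. So the form-orthogonal projection $\Pi$ onto $\mathcal D$ exists, and it commutes with $\mathcal H$ and $*$.

Fix a small $\gamma>0$ and put $\rho=e^{-\gamma|x|}$. We take $\gamma$ so small that $b$, the elements of $\mathcal D$, and their derivatives are $O(\rho^6)$.

The next lemma is the only smoothing estimate we need.

**Lemma 5.** Let $\nu\in\mathbb R$. Let $U\in H^1$ and $g,h\in L^1$ be compactly supported, with $(\mathcal H-\nu)U=g+h'$. Then
$$\|\rho U\|\le C\big(\|g\|_{L^1}+\|h\|_{L^1}+\|\Pi U\|\big),$$
where $C$ is independent of $\nu$ and of the supports.

*Proof.* Write $\mathcal H=\operatorname{diag}(1,-1)(1-\partial_x^2)+W$, where $|W|\lesssim b$. Put $f=g-WU$.

For real $a\neq0$ let $K_a(x)=e^{-\sqrt a|x|}/(2\sqrt a)$. When $a<0$, either imaginary root is allowed. Let $K_0=-|x|/2$. In all cases $|K_a'|\le\frac12$. Since $U$ has compact support,
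$$\pm U^\pm=K_a*f^\pm+K_a'*h^\pm,\qquad a=1\mp\nu. \tag{12}$$

Suppose the lemma fails. Then there is a sequence with $\|\rho U_n\|=1$ along which the right side of the estimate tends to zero. The $f_n$ are bounded in $L^1$. In (12), the first term is uniformly Lipschitz and the second tends to zero uniformly.

If $|\nu_n|\to\infty$, the first term also tends to zero uniformly, which is impossible. So along a subsequence $\nu_n\to\nu$, $|U_n|\lesssim\langle x\rangle$, and $U_n\to U$ locally uniformly. The limit satisfies
$$\|\rho U\|=1,\qquad\mathcal HU=\nu U,\qquad\Pi U=0 .$$
Also $f_n\to f=-WU$ in $L^1$, and $f$ decays exponentially. Consider each component of $U$, with its limiting value of $a$.

- If $a>0$, the component decays exponentially by (12).
- If $a<0$, the limit of (12) holds for both roots. So the Fourier transform of $f^\pm$ vanishes at both points $\pm\sqrt{|a|}$, and the component again decays exponentially.
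- If $a=0$, multiply (12) at $x=0$ by $2\sqrt{a_n}$ and pass to the limit to get $\int f^\pm=0$. (If $a_n=0$, integrate the equation instead.) The derivative of the component is $\mp\frac12\operatorname{sgn}*f^\pm$, which then decays exponentially. So the component is bounded.

Thus $U$ is bounded, and $U\in L^2$ unless $\nu=\pm1$. By Lemma 4, $U\in\mathcal D$. Hence $U=\Pi U=0$, a contradiction. ∎

## 5. The Fermi golden rule

Let $-2/3\le\varepsilon<0$. Insert $\vec v=z\xi+\bar z\xi^*$ into the quadratic terms of the equation for $i\vec v_t$. By (9), the coefficient of $z^2$ is
$$G^\pm=\pm2bp\,\xi^\pm(\xi^++\xi^-)+2(\varepsilon-b)(\xi^+-\xi^-)(\xi^\pm)'. \tag{13}$$

**Proposition 6.** For $\varepsilon$ outside a finite set $\mathcal Z\subset[-2/3,0)$, there is a bounded real solution of $\mathcal H\Theta=2\lambda\Theta$ with $\Gamma:=[G,\Theta]\ne0$.

*Proof.* **Step 1: analyticity.** For $\nu>1$ put $k=\sqrt{\nu-1}$. The equation $\mathcal HU=\nu U$ has real Jost solutions
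$$J_1\sim(\cos kx,0),\qquad J_2\sim(\sin kx,0),\qquad J_3\sim(0,e^{-\sqrt{1+\nu}\,x})\qquad(x\to+\infty).$$
They are constructed by contraction on a half-line; see [KS, §5]. For real $(\varepsilon,\nu)$ in a compact set, they and their derivatives are uniformly bounded on $[0,\infty)$. They are locally analytic in $(\varepsilon,\nu)$, in a norm allowing arbitrarily small exponential growth. The solutions $J_1,J_2$ are unique modulo $J_3$.

Let $(\theta_1,\theta_2,\theta_3)$ be the cross product of the two rows of the $2\times3$ matrix $(J_1(0),J_2(0),J_3(0))$. Put $\Theta=\sum\theta_jJ_j$. This function does not depend on the choice of $J_1,J_2$. It vanishes at $0$, so it is odd and bounded on $\mathbb R$.

At $(\varepsilon,\nu)=(0,2)$ the system decouples, and $J_3^-(0)\ne0$ because $L_0+2>0$. So there $\Theta$ is a nonzero multiple of $(\psi,0)$, where
$$\psi=F^*\cos x=\sin x+p\cos x .$$
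We divide $\Theta$ by this constant and take $\nu=2\lambda(\varepsilon)$.

The eigenvalue $\lambda^2$ of $\mathcal M$ is simple and isolated. So $\lambda$ is analytic in $\varepsilon$, and locally $\xi$ can be chosen analytic in an exponentially weighted space. Thus $\Gamma$ is analytic near each point of $[-2/3,0)$, up to a nonzero factor from the normalization of $\xi$.

It now suffices to prove that, with a suitable normalization,
$$\lim_{\varepsilon\to0^-}\frac{\Gamma}{\varepsilon}=\frac{3\pi}{2\sinh(\pi/2)}. \tag{14}$$
Indeed, the zeros of $\Gamma$ are then isolated and do not accumulate at $0$.

**Step 2: expansion of $\xi$.** Put $\kappa^2=1-\lambda=O(\varepsilon^2)$. The eigenvalue equations are
$$(L_0-1+\kappa^2)\xi^+=-\varepsilon b(\xi^+-\xi^-),\qquad(L_0+\lambda)\xi^-=\varepsilon b(\xi^+-\xi^-). \tag{15}$$
First normalize $\|\xi^+\|_\infty=1$. The second equation gives $\|\xi^-\|_{H^2}\lesssim|\varepsilon|$. Then $(-\partial_x^2+1+\lambda)\xi^-=O(|\varepsilon|b)$, so $\xi^-=\varepsilon g$ with $g$ bounded in $W^{1,1}\cap W^{1,\infty}$.

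The first equation bounds $(\xi^+)''$, and hence $(\xi^+)'$. The solutions of $(L_0-1)u=0$ are spanned by $p$ and $xp-1$. Variation of constants from $x=0$ gives
$$\xi^+=a_0p+\varepsilon f,\qquad a_0=(\xi^+)'(0),\qquad|f|+|f'|\lesssim\langle x\rangle^3 .$$
The Dirichlet Green function of $-\partial_x^2+\kappa^2$ on the half-line is at most $\min(x,x')$. Therefore
$$1\lesssim\int_0^\infty x\big(b^2|\xi^+|+|\varepsilon|b\big)\,dx\lesssim|a_0|+|\varepsilon| .$$
So we may renormalize to $a_0=1$ and keep all these bounds. By (15),
$$(L_0-1)f\to-bp,\qquad(L_0+1)g\to bp, \tag{16}$$
boundedly and locally uniformly as $\varepsilon\to0^-$.

**Step 3: cancellation at order zero.** Let $Z=(bp,0)$. Since $Z$ decays, $\Gamma=[\tilde G,\Theta]$ with $\tilde G=G+(\mathcal H-2\lambda)Z$.

We have $(L_0-2)(bp)=-2bp(1-2b^2)$, which cancels the value of $G^+$ at $\varepsilon=0$, $\xi=(p,0)$. What remains is
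$$\varepsilon^{-1}\tilde G^+=2(\xi^+-\xi^-)(\xi^+)'+b^2p+2bg+2b(2-3b^2)f-2bpf'+O(|\varepsilon|b\langle x\rangle^6),$$
$$\varepsilon^{-1}\tilde G^-=O(b+|\varepsilon g'|).$$
Since $\Theta\to(\psi,0)$ boundedly and locally uniformly, $\tilde G^-$ contributes $o(1)$ to $\Gamma/\varepsilon$. So does the term $\xi^-(\xi^+)'$.

The only remaining term that is not uniformly localized is $2h$, where $h=\xi^+(\xi^+)'$. We have $h(+\infty)=0$ and
$$h'=((\xi^+)')^2+\kappa^2(\xi^+)^2+O(b).$$
It follows that $\int_R^\infty|h'|\le|h(R)|+Ce^{-R}$. Using $\Theta^+=-(\Theta^+)''/(2\lambda-1)+O(b)$ and integrating by parts,
$$\Big|\int_R^\infty h\Theta^+\Big|\lesssim|h(R)|+e^{-R}.$$
Since $h\to b^2p$ locally uniformly, we conclude that $\int h\Theta^+\to\int b^2p\psi$. Thus
$$\frac\Gamma\varepsilon=3\int b^2p\psi+2\int b\psi g+2\int f\big[b(2-3b^2)\psi+(bp\psi)'\big]+o(1).$$

**Step 4: evaluation.** Since $\psi'+p\psi=2\cos x$, the bracket equals $2bp\cos x$. Moreover,
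$$(L_0-1)(b\sin x)=2bp\cos x,\qquad(L_0+1)(b\sin x)=2b\psi .$$
By (16), the $g$ term tends to $\int b^2p\sin x$, and the $f$ term tends to $-2\int b^2p\sin x$.

Let $I_0=\int b^2\cos x=\pi/\sinh(\pi/2)$. From $(b^2)'=-2b^2p$ and $(b^2)''=-2b^2+6b^2p^2$ we get
$$\int b^2p\sin x=\tfrac12I_0,\qquad\int b^2p^2\cos x=\tfrac16I_0 .$$
So the limit of $\Gamma/\varepsilon$ is $3(\frac12+\frac16)I_0+\frac12I_0-I_0=\frac32I_0$. This is (14). ∎

## 6. Traveling walls and modulation

From now on $\varepsilon$ is as in Theorem 3. When $\varepsilon>0$, set $z=0$ and omit everything involving $\xi$.

**Traveling walls.** By (7), $i\mathcal G_c$ commutes with the involution $v(x)\mapsto-\bar v(-x)$. The fixed functions have $v_1$ odd and $v_2$ even. On them, the linearization $v\mapsto L_0v_1+iL_\varepsilon v_2$ is an isomorphism $H^4\to H^2$. For small $\gamma$ it remains one with the weight $\cosh5\gamma x$.

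The implicit function theorem gives a smooth curve $v_c$ in the weighted $H^4$ space with
$$\mathcal G_c[v_c]=0,\qquad v_c=-\tfrac{ic}2L_\varepsilon^{-1}b+O(c^2),\qquad P[v_c]=-\beta c+O(c^2). \tag{17}$$
We let $Q_c$ be the map with coordinate $v_c$.

Let $i\vec v_t=\mathcal H_c\vec v$ be the linearization of $v_t=\mathcal G_c[v]$ at $v_c$. Since $[\xi,\xi]\ne0$, the eigenvalue $\lambda$ of $\mathcal H$ is algebraically simple. It lies outside the essential spectrum, also in the weighted space when $\gamma$ is small. So it continues to a smooth eigenpair $(\lambda_c,\xi_c)$ of $\mathcal H_c$ in that space.

The operator $\mathcal H_c$ commutes with $U(x)\mapsto\bar U(-x)$. By uniqueness of the continuation, $\lambda_c$ is real.

**Decomposition.** Define a profile $V=V(c,z)$ and a remainder $\eta$ by
$$\vec V=\vec v_c+z\xi_c+\bar z\xi_c^*,\qquad v=\Phi(V,\eta):=\frac{V+\eta}{1-\bar V\eta}.$$
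We choose $(y,c,z)\in\mathbb R^2\times\mathbb C$ so that
$$\Pi\vec\eta=0. \tag{18}$$
At $m_0$, the derivatives of $\vec\eta$ in these parameters are
$$\tfrac12d_0,\quad\tfrac i2d_1,\quad-(\xi+\xi^*),\quad-i(\xi-\xi^*).$$
They form a real basis of $\{U\in\mathcal D:U=U^*\}$. So Theorem 2 and the implicit function theorem give the decomposition for all time.

Differentiate (18) in time, using $v_t=\mathcal G_0[v]+\sigma X$ and $\|\mathcal G_0[v]\|_{H^{-1}}\lesssim\delta$. This gives an invertible linear system for $(\sigma,\dot c,\dot z)$ whose coefficients are continuous in $m\in\mathcal X$. Hence the parameters are $C^1$, and
$$\|\eta\|_{H^1}+|c|+|z|+|\sigma|+|\dot c|+|\dot z|\lesssim\delta. \tag{19}$$

**The equation for $\eta$.** For fixed $V$, the map $\Phi(V,\cdot)$ is a holomorphic isometry of the sphere. Therefore
$$\Phi_{\eta\eta}-\frac{2\bar\Phi\,\Phi_\eta^2}{1+|\Phi|^2}=-\frac{2\bar\eta\,\Phi_\eta}{1+|\eta|^2}.$$
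Substitute $v=\Phi(V,\eta)$ in the equation and divide by $\Phi_\eta$. By this identity, the terms in $\eta''$ and $\eta'^2$ are exactly those of $\mathcal F_\sigma[\eta]$. Thus
$$\eta_t=\mathcal F_\sigma[\eta]+g,\qquad g=g_0+g_1\eta'. \tag{20}$$

Here $g_0,g_1$ are smooth functions of $(b,p,\sigma,\mathbf V,\eta)$, where $\mathbf V=(V,V',V'',V_t)=O(\delta\rho^5)$. They vanish when $b=0$ and $\mathbf V=0$. So their derivatives in $\eta$ and $\sigma$ are $O(\rho^5)$. Taylor's formula and (9) give
$$g=2ib^2\eta+2\varepsilon b\operatorname{Im}\eta+S+O\big(\delta\rho^5(|\eta|+|\eta'|)\big),\qquad S=\frac{\mathcal G_\sigma[V]-V_t}{1+|V|^2}. \tag{21}$$
Consequently
$$i\vec\eta_t=\mathcal H\vec\eta+i\vec S+i\vec N,\qquad|N|\lesssim\delta(|\eta|+|\eta'|+|\eta'|^2). \tag{22}$$

Put $\mathfrak m=|\sigma-c|+|\dot c|+|i\dot z-\lambda_cz|$. Write $\mathcal G_\sigma[V]=\mathcal G_c[V]+(\sigma-c)X[V]$ and expand about $v_c$. This yields
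$$i\vec S=D+z^2G+|z|^2G_0+\bar z^2G_2+O\big(\delta\rho^5(|z|^2+\mathfrak m)\big). \tag{23}$$
Here $G$ is given by (13), the fixed functions $G_0,G_2$ are $O(\rho^5)$, and
$$D=\tfrac i2(\sigma-c)d_0-\tfrac12\dot c\,d_1-(i\dot z-\lambda_cz)\xi-(i\dot{\bar z}+\lambda_c\bar z)\xi^* .$$
In particular $D\in\mathcal D$, and $\|D\|$ is comparable to $\mathfrak m$.

**Norms.** We choose a large number $A\ge1/\gamma$, and then $\delta$ small in terms of $A$. In particular $|c|\le1/A$. The constants $C$ and those implied by $\lesssim$ do not depend on $A$, while $C_A$ may. Set
$$\zeta=\operatorname{sech}(x/A),\qquad u=\zeta e^{-icx/2}\eta,\qquad\ell=\|\rho\eta\|,\qquad\Sigma^2=\|u'\|^2+\ell^2 .$$
Then $|u(x)|\lesssim\langle x\rangle^{1/2}\Sigma$ and $\zeta|\eta'|\le|u'|+2|u|/A$. Therefore
$$\|\rho^2\eta'\|+\|\eta'\|_{L^2(|x|\le2A)}\lesssim\Sigma,\qquad\|\zeta^2\eta\|+\|\eta\|_{L^2(|x|\le2A)}\lesssim A\Sigma. \tag{24}$$

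Apply $\Pi$ to (22), and use (18) and (23). This gives
$$\mathfrak m\lesssim|z|^2+\|\Pi\vec N\|\lesssim|z|^2+\delta\Sigma, \tag{25}$$
and hence
$$|S|\lesssim\rho^5(|z|^2+\delta\Sigma),\qquad|g|\lesssim\rho^5\big(|\eta|+\delta|\eta'|+|z|^2+\delta\Sigma\big). \tag{26}$$

## 7. Three spacetime estimates

Let $\vartheta$ denote any quantity of the form $CA^{-1/2}+C_A\delta$.

**Proposition 7.** For every $T>2$,
$$\int_0^T\Sigma^2\le C_A\delta^2+C\int_0^T(\ell^2+|z|^4), \tag{27}$$
$$\int_0^T\ell^2\le C_A\delta^2+C\int_0^T|z|^4+\vartheta\int_0^T\Sigma^2, \tag{28}$$
$$\int_0^T|z|^4\le C_A\delta^2+\vartheta\int_0^T\Sigma^2. \tag{29}$$

### 7.1. The virial estimate (27)

Write
$$s=|\eta|^2,\quad j=\operatorname{Im}(\bar\eta\eta'),\quad\mathfrak p=\frac j{1+s},\quad\mu=\frac s{1+s},\quad\mathfrak e=|\eta|(|\eta|^2+|\eta'|^2).$$

**Cubic terms.** We argue as in [KMM]. Integration by parts and Cauchy–Schwarz give
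$$\int\zeta^2|\eta|^3=\int\cosh(x/A)|u|^3\le3A\int\cosh(x/A)|u|^2|u'|\le3A\|u'\|\,\|\eta\|_\infty^{1/2}\Big(\int\zeta^2|\eta|^3\Big)^{1/2}.$$
Together with $\zeta|\eta'|\le|u'|+|u|$, this gives
$$\int\zeta^2\mathfrak e\le C_A\delta\Sigma^2. \tag{30}$$

**Local balance laws.** From (8),
$$2\omega_\eta(\mathcal F_\sigma[\eta],\eta')=-\Big(\frac{|\eta'|^2-s}{(1+s)^2}\Big)',$$
$$\alpha_\eta(\mathcal F_\sigma[\eta])=\tfrac12(\log(1+s))''-|\eta'|^2-s+\sigma j+O(\mathfrak e).$$
So (10) and (20) yield
$$\mathfrak p_t=-\mathcal T'+(\alpha_\eta(g))'+2\omega_\eta(g,\eta'), \tag{31}$$
where
$$\mathcal T=2|\eta'|^2-\tfrac12(\log(1+s))''-\sigma j+O(\mathfrak e).$$
A direct computation also gives
$$\mu_t=-\Big(\frac{2j}{(1+s)^2}-\sigma\mu\Big)'+2\varepsilon w_2(\eta)\mu'+\frac{2\operatorname{Re}(\bar\eta g)}{(1+s)^2}. \tag{32}$$

The term $2\varepsilon w_2\mu'$ is $O(\mathfrak e)$, but it is neither localized nor a derivative. We can therefore integrate (32) only against a weight that is $O(\zeta^2)$.

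**The functional.** Define
$$\varphi=A\tanh(x/A),\qquad\tilde\varphi=\varphi-A\tanh x,\qquad\mathcal I=\int\varphi\,\mathfrak p-\frac c2\int\tilde\varphi\,\mu .$$
Then
$$\varphi'=\zeta^2,\quad|\varphi|\le|x|,\quad\tilde\varphi'=\zeta^2-Ab^2,\quad|\tilde\varphi|\le A\zeta^2,\quad|\mathcal I|\le C_A\delta^2 .$$
By (31) and (32),
$$\begin{aligned}\dot{\mathcal I}={}&\int\zeta^2\Big(2|\eta'|^2-(\sigma+c)j+\frac{c\sigma}2s\Big)-\frac12\int(\zeta^2)''s\\&+\frac{cA}2\int b^2(2j-\sigma s)-\frac{\dot c}2\int\tilde\varphi\mu\\&+O\Big(A\int\zeta^2\mathfrak e\Big)+O\Big(\int\langle x\rangle|g|(|\eta|+|\eta'|)\Big).\end{aligned}$$

We bound the errors in turn.

- The $b^2$ term and the $\mathfrak e$ term are at most $C_A\delta\Sigma^2$, by (24) and (30).
- By (19) and (24), $\int\zeta^2(|j|+s)\lesssim\delta A\Sigma$. So the $\dot c$ term is at most $C_A\delta\,\mathfrak m\Sigma$. So is the cost of replacing $\sigma$ by $c$ in the first line.
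- The last term is at most $C(\ell+|z|^2+\delta\Sigma)\Sigma$, by (26).

With $\sigma$ replaced by $c$, the first line equals
$$2\int\zeta^2\Big|\eta'-\frac{ic}2\eta\Big|^2-\frac12\int(\zeta^2)''s=2\|u'\|^2+\int(\log\zeta)''|u|^2=2\|u'\|^2-\frac1{A^2}\int\zeta^2|u|^2 .$$
Now use $|u(x)-u(0)|^2\le x\int_0^x|u'|^2$ and $\int_0^\infty x\operatorname{sech}^2x\,dx=\log2$. This gives
$$\frac1{A^2}\int\zeta^2|u|^2\le2\log2\,\|u'\|^2+\frac4A|u(0)|^2\le\frac32\|u'\|^2+\frac CA\Sigma^2 .$$

Collecting terms and using (25),
$$\dot{\mathcal I}\ge\tfrac12\|u'\|^2-\vartheta\Sigma^2-C(\ell+|z|^2)\Sigma\ge\tfrac14\Sigma^2-C(\ell^2+|z|^4).$$
Integration in time gives (27).

### 7.2. The smoothing estimate (28)

Let $\chi=\chi_0(x/A)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By (22),
$$i(\chi\vec\eta)_t=\mathcal H(\chi\vec\eta)+\mathcal C+i\chi\vec S+i\chi\vec N,\qquad\mathcal C=\operatorname{diag}(1,-1)(\chi''\vec\eta+2\chi'\vec\eta\,'). \tag{33}$$
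By (18), (19) and (24),
$$\|\mathcal C\|\lesssim A^{-1}\Sigma,\qquad\|\chi N\|_{L^1}\le C_A\delta\Sigma,\qquad\|\Pi(\chi\vec\eta)\|\lesssim e^{-\gamma A}\Sigma. \tag{34}$$

Write $i\chi\vec N=g_N+h_N'$. Here $g_N$ is a multiple of a fixed bump function with the same integral as $i\chi\vec N$, and $h_N$ is the primitive of the difference. Both are supported in $[-2A,2A]$, and
$$\|g_N\|+\|h_N\|\le C_A\delta\Sigma .$$

Multiply (33) by a $1$-Lipschitz function of time with values in $[0,1]$, equal to $1$ on $[1,T-1]$ and to $0$ outside $[0,T]$. This adds a source of size $O(\delta)$ in $L^2_{t,x}$.

Take the Fourier transform in time and apply Lemma 5 at almost every frequency. For the term with $S$, use $\|f\|_{L^1}\lesssim\|\rho^{-1}f\|$. For all other terms, use $\|f\|_{L^1}\le2A^{1/2}\|f\|$, which holds for functions supported in $[-2A,2A]$. Plancherel's theorem, (26) and (34) give
$$\int_1^{T-1}\|\rho\chi\eta\|^2\le C_A\delta^2+C\int_0^T|z|^4+\Big(\frac CA+C_A\delta^2\Big)\int_0^T\Sigma^2 .$$

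Finally, $\ell\lesssim\delta$ at all times. Taking $A\ge2/\gamma$, the bound $|\eta|\lesssim\zeta^{-1}\langle x\rangle^{1/2}\Sigma$ gives $\|\rho(1-\chi)\eta\|\lesssim e^{-\gamma A/4}\Sigma$. This proves (28).

### 7.3. Damping of the internal mode (29)

Let $\varepsilon<0$, let $\Theta$ be as in Proposition 6, and put $Y=[\chi\vec\eta,\Theta]$. Then $|Y|\le C_A\Sigma$.

Since $2\lambda\notin\{0,\pm\lambda\}$, we have $[\mathcal D,\Theta]=0$. By (34), $\|\mathcal C\|_{L^1}\lesssim A^{-1/2}\Sigma$. Pair (33) with $\Theta$, and use (23), (25) and (34):
$$i\dot Y=2\lambda Y+\Gamma z^2+\Gamma_0|z|^2+\Gamma_2\bar z^2+O\big(\vartheta(\Sigma+|z|^2)\big),$$
where $\Gamma_k=[G_k,\Theta]$. We also have
$$i\dot z=\lambda z+O(\delta|z|+\mathfrak m).$$

Define
$$\mathcal J=\operatorname{Re}\frac i\Gamma\Big(\bar z^2Y+\frac{\Gamma_0}{2\lambda}z\bar z^3+\frac{\Gamma_2}{4\lambda}\bar z^4\Big).$$
In $\dot{\mathcal J}$, the terms in $\bar z^2Y$, $z\bar z^3$ and $\bar z^4$ cancel. What remains is
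$$\dot{\mathcal J}=|z|^4+O\big(\vartheta(\Sigma^2+|z|^4)\big).$$
Since $|\mathcal J|\le C_A\delta^2$, integration gives (29). This completes the proof of Proposition 7. ∎

## 8. Proof of Theorem 3

Insert (28) and (29) into (27). Fix $A$ large and then $\delta$ small, so that the terms containing $\vartheta$ can be absorbed. Letting $T\to\infty$,
$$\int_0^\infty(\Sigma^2+|z|^4)\,dt\le C_A\delta^2. \tag{35}$$
By (24), the norm in (3) is $O(\Sigma+|z|)$. Together with $\Sigma\lesssim\delta$, this proves (3).

**Decay of $\eta$ and $z$.** The remainder $\eta$ is bounded in $H^1$, and $\eta_t$ is bounded in $H^{-1}$. So $\ell^2$ is Lipschitz in time. By (19), so is $|z|^4$. Both are integrable by (35), so both tend to zero. Hence $\eta\to0$ weakly in $H^1$, and $\|\rho\eta\|_\infty\to0$.

By (8) and (20),
$$N=(\sigma+g_1|_{\eta=0})\eta'+O\big(|\eta|(1+|\eta'|^2)\big).$$
The coefficient of $\eta'$ is bounded in $W^{1,\infty}$. Integrating by parts gives $\|\Pi\vec N\|\lesssim\|\rho\eta\|_\infty\to0$. By (25), $\dot y-c\to0$.

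**Convergence of the velocity.** Integrate (31) in $x$ and use (26):
$$\Big|\frac d{dt}\int\mathfrak p\Big|\le2\int|g||\eta'|\lesssim\Sigma^2+|z|^4 .$$
By (35), $\int\mathfrak p$ has a limit as $t\to\infty$. By (19), this limit is $O(\delta^2)$.

Since $\Phi(V,0)=V$ and $\Phi(0,\eta)=\eta$, we can write
$$\alpha_v(v')-\alpha_V(V')-\alpha_\eta(\eta')=h_0(V,\eta)V'+h_1(V,\eta)\eta' .$$
Here $h_0,h_1$ are smooth, take values in the real-linear forms, and satisfy $h_0(V,0)=0$ and $h_1(0,\eta)=0$. Thus $h_0=O(|\eta|)$ and $h_1=h_1(V,0)+O(|V||\eta|)$, with $h_1(V,0)=O(|V|)$.

Integrate $h_1(V,0)\eta'$ by parts, and note that $b\,|w_2(v)-w_2(V)|\lesssim b|\eta|$. We obtain
$$P[v]=P[v_{c(t)}]-2\int\mathfrak p+O(\ell+|z|).$$
The left side is constant, so $P[v_{c(t)}]$ converges. By (17) and $\beta\ne0$, $c(t)$ converges to a limit $c_+$, and
$$-\beta c_+=P[v(0)]+O(\delta^2).$$
Since $y(0)=O(\delta)$, we have $P[v(0)]=\int b\,m_1(0)+O(\delta^2)$. This proves (2).

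Finally, $c\to c_+$, $z\to0$ and $\eta\to0$ locally uniformly. So $v=\Phi(V,\eta)\to v_{c_+}$ locally uniformly. Since $v$ is bounded in $H^1$, the convergence also holds weakly in $H^1$. ∎
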